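\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Gm{\mathbb{G}_m}
\def\GL{{\rm GL}}
\def\Fr{{\rm Fr}}
\def\calH{\mathcal{H}}
\def\calS{\mathcal{S}}
\def\calO{\mathcal{O}}
\def\calZ{\mathcal{Z}}
\def\calW{\mathcal{W}}
\def\frakd{\mathfrak{d}}
\def\frakp{\mathfrak{p}}
\def\bfF{{\bf F}}
\def\ep{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Braverman--Kazhdan kernels and Poisson summation\\ over function fields}
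\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group over a finite field $\F_q$ and let $\rho$ be a representation of its dual group. Braverman and Kazhdan attached to $\rho$ an exotic Fourier operator on $G(\F_q((t)))$, defined spectrally by gamma factors. They asked for an explicit description of its kernel and conjectured a Poisson summation formula. We give an explicit formula for the kernel for every $G$, $\rho$ and $q$: its value on a test function is a finite exponential sum over $G(\F_q(t))$ weighted by the basic function. Over any global function field we construct a summation formula with boundary terms, invariant under the Fourier operator and under rational translations. The boundary terms vanish for functions with compact support at two places. For general linear groups we also prove the conjectured statement, in which one place suffices.
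\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a split connected reductive group over a finite field $k=\F_q$ of characteristic $p$, let $G^\flat$ be its complex dual group and let $\rho:G^\flat\to\GL_N$ be a representation. As in \cite{BK} we assume given a character $\sigma:G\to\Gm$ whose dual cocharacter $\sigma^\flat$ satisfies $\rho(\sigma^\flat(z))=z\cdot{\rm Id}$. Any pair $(G,\rho)$ acquires such a character after replacing $G$ by $G\times\Gm$. We denote by $\delta:\Gm\to G$ the central cocharacter dual to $\det\rho$, so that $\sigma(\delta(z))=z^N$.

Put $K=k((t))$. Genestier and V. Lafforgue \cite{GL} attach a semisimple Langlands parameter $\varphi_\pi$ to each irreducible smooth representation $\pi$ of $G(K)$. It agrees with the parameter of Fargues and Scholze \cite{LH}. We put $V_\pi=\rho\circ\varphi_\pi$. The map $\pi\mapsto V_\pi$ takes the place of the transfer of Lusztig series which is used for the finite group $G(k)$ in \cite{LL}.

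\bigskip

{\bf Exotic Fourier operators}
\bigskip

\noindent Fix a non-trivial character $\psi:k\to\C^\times$ and let $\psi_0(x)=\psi(\Res_0\, x\,dt/t)$ for $x\in K$. The gamma function $\pi\mapsto\gamma(\frac12,V_\pi,\psi_0)$ is rational on the Bernstein variety. It defines an operator $\bfF$ on functions $h\in C_c^\infty(G(K))$, which is given by an invariant distribution $\Phi_\rho$, the \emph{Fourier kernel} (see \S\ref{spectral}):
$$
\bfF(h)(x)=\int_{G(K)}\Phi_\rho(xy)h(y)\,dy.
$$
For the standard representation of $\GL_N$ the kernel is $\psi_0(\Tr g)\,|\det g|^{-N/2}$ times the self-dual additive measure \cite{GJ}.

The main problem of \cite{BK} is to describe $\Phi_\rho$ without using Langlands parameters. For $G(k)$, Braverman and Kazhdan conjectured a formula, which Laumon and Letellier proved for all $G$ and $\rho$ \cite{LL}; see also \cite{Ch}. Over local fields the spectral construction of $\bfF$ has been developed in \cite{Laf3,Getz,HY}. Explicit kernels, however, are available in the literature only for special pairs $(G,\rho)$, such as tori, standard representations, and the groups ${\rm SL}_2$ and $\GL_2$ treated by Luo and Ng\^o \cite{LN}. Our first aim is to give a formula for all $(G,\rho)$.

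\bigskip

{\bf Description of $\Phi_\rho$ in terms of exponential sums}
\bigskip

\noindent Put $F=k(t)$. For a closed point $v$ of $\Gm={\rm Spec}\,k[t,t^{-1}]$, with residue field of order $q_v$, let $b_v$ be the \emph{basic function} on $G(F_v)$. This is the spherical function with Satake transform $\sum_{j\geq0}q_v^{-j/2}\Tr\Sym^j\rho$. For $\xi\in G(F)$ put
$$
b(\xi)=\prod_{v\in\Gm}b_v(\xi).
$$
If $b(\xi)\neq0$ then $\sigma(\xi)$ is a Laurent polynomial, and we denote by $p_m(\xi)\in k$ the sum of the $m$-th powers of its non-zero roots. Let $\Gamma_{n,m}$ be the set of $\xi\in G(F)$ such that $\delta(t^m)^{-1}\xi$ is regular at $\infty$ and congruent to $1$ modulo $t^{-n}$.

Our main result is the following (see Theorem \ref{kernel}).

\begin{theorem}\label{A}
Let $h\in C_c^\infty(G(K))$. If $n$ is large enough in terms of $h$, and $m$ is prime to $2p$ and large enough in terms of $n$, then
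\begin{equation}\label{main}
\Phi_\rho(h)=\sum_{\xi\in\Gamma_{n,m}}h(\xi)\,b(\xi)\,\psi\left(-\frac{p_m(\xi)}{m}\right).
\end{equation}
The sum has finitely many non-zero terms.
\end{theorem}

There is no restriction on $p$ or on the depth of $h$. The right hand side involves only the Satake isomorphism. Applied to the groups $G\times\GL_r$, the formula determines $V_\pi$ for every $\pi$ (Corollary \ref{lifting}). It thus gives a description of the lifting by gamma functions, which was the goal of \cite{BK}. It is not of the shape proposed there, which is a descent from a maximal torus.

\bigskip

{\bf Geometric realization of $\Phi_\rho$}
\bigskip

\noindent The terms of (\ref{main}) are indexed by the $k$-points of a space of rational maps from $\mathbb{P}^1$ to $G$, and $b$ is the trace function of a sheaf coming from the Beilinson--Drinfeld Grassmannian. Pushing forward to the loop group, we obtain explicit complexes whose trace functions are the values of $\Phi_\rho$ on cosets of congruence subgroups (Theorem \ref{geom}). This is a loop group counterpart, at the level of $k$-points, of the geometric realization in \cite{LL}.

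\bigskip

{\bf Poisson summation}
\bigskip

\noindent Let now $F$ be any function field with field of constants $k$, and let $\A$ be its ring of adeles. Let $\calS(\A)$ be a restricted tensor product of local Schwartz spaces in the sense of \S\ref{schwartz}. For every $G$ one may take the space generated by the compactly supported functions, the basic function, translations and $\bfF$. For $G=\GL_r$ one may also take the larger space defined by local $L$-factors. Put
$$
\Theta(f)=\sum_{\xi\in G(F)}f(\xi).
$$
Braverman and Kazhdan conjectured \cite[\S1]{BK} that there is an $\bfF$-invariant linear form on the Schwartz space which equals $\Theta(f)$ whenever one local factor of $f$ has compact support.

Let $\calH_v^{\rm bd}\subset C_c^\infty(G(F_v))$ be the sum of the Bernstein components whose cuspidal support has, up to twist, a bounded parameter. It contains all principal series components, and it is the whole space if $G=\GL_r$. We prove the following (Theorems \ref{poisson}, \ref{boundary} and \ref{oneplace}).

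\begin{theorem}\label{B}
Let $G$ and $\rho$ be arbitrary, and let $f=\bigotimes f_v$ denote a pure tensor in $\calS(\A)$.

\noindent(1) If $f_v$ and $\bfF(f_w)$ have compact support for two distinct places $v,w$, then $\Theta(f)=\Theta(\bfF f)$.

\noindent(2) There is a linear form $\Theta_\rho$ on $\calS(\A)$, invariant under $\bfF$ and under $G(F)\times G(F)$, such that $\Theta_\rho(f)=\Theta(f)$ whenever two local factors of $f$ have compact support.

\noindent(3) There is an $\bfF$-invariant linear form $\Theta'_\rho$ on $\calS(\A)$ such that $\Theta'_\rho(f)=\Theta(f)$ whenever $f_v\in\calH_v^{\rm bd}$ for one place $v$. In particular the above conjecture holds for $\GL_r$ and every $\rho$.
\end{theorem}

L. Lafforgue showed that automorphic transfer to $\GL_N$ implies non-linear Poisson formulas, with boundary terms defined by a regularization \cite{Laf2,Laf3}. The same spectral method is used in \cite{GGH}. Assertion (1) is a result of this kind, and we claim no originality for its method. The difficulty in (2) and (3) is the non-tempered spectrum, where the poles of an $L$-function coming from $H^0$ and from $H^2$ can coincide. For (2) we observe that each compactly supported factor cancels one copy of $H^0$. Once two copies are cancelled, a pole can be assigned to the side where its multiplicity is larger. No form of the Ramanujan or Arthur conjectures is needed.

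We deduce Theorem \ref{A} from (1) on $\mathbb{P}^1$. At $\infty$ we use a highly ramified function whose Fourier transform is supported in a small neighbourhood of $1$. One side of the summation formula then has a single term. Isolating a local factor by a highly ramified twist goes back to Deligne \cite{De}, and it is used together with Poincar\'e series in \cite{GaLo,GL} to characterize gamma factors. What is new here is that it yields a formula for the kernel. As in \cite{LL}, operators are compared through their gamma functions.

Our proofs rely on \cite{VL,GL}, so they do not give an independent proof of the functional equation. We do not obtain effective bounds for $n$ and $m$. For general $G$ we do not prove the one-place statement outside $\calH_v^{\rm bd}$, and we do not claim that $\Theta'_\rho$ is invariant under $G(F)$.

\section{Reminders and notations}

Let $X$ be a smooth projective geometrically connected curve over $k$, with function field $F$ and Weil group $W_F$. For a place $v$ we denote by $\calO_v\subset F_v$ the ring of integers, by $d_v$ the degree, by $I_v\subset W_v$ the inertia and Weil groups, and by $\Fr_v$ a geometric Frobenius element. We put $q_v=q^{d_v}$. Class field theory sends uniformizers to geometric Frobenius elements. We fix a non-trivial character $\bigotimes\psi_v$ of $\A/F$, a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb{Q}}_\ell\simeq\C$.

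\subsection{Hecke algebras}\label{hecke}

Put $\calH_v=C_c^\infty(G(F_v))$ and $\calH_\A=C_c^\infty(G(\A))$. We give $G(\calO_v)$ volume $1$ and denote by $1_v$ its characteristic function. For a function $f$ we put $f^\vee(g)=f(g^{-1})$.

For $x\in F_v^\times$ put $\deg x=d_v\val(x)$, and for $g\in G(F_v)$ put $\deg g=\deg\sigma(g)$. Summing over $v$ we get a degree on $G(\A)$ which vanishes on $G(F)$. The restriction of a function $f$ to the elements of degree $d$ is denoted by $f_d$. For a representation $\pi$ and $z\in\C^\times$ we put $\pi_z=\pi\otimes z^{\deg}$, so that $\pi_z(h)=\sum_d\pi(h_d)z^d$.

For a standard Levi subgroup $M$ let $\Lambda_M$ be the connected centre of $M^\flat$. An element $\lambda\in\Lambda_M$ defines unramified characters of $M(F_v)$ and $M(\A)$: if $\alpha$ is a character of $M$, then $\alpha^\flat(z)$ defines $x\mapsto z^{\deg\alpha(x)}$. We denote by $\tau_\lambda$ the corresponding twist of a representation $\tau$. Parabolic induction is always normalized.

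We recall the description of the Bernstein centre $\calZ_v$ from \cite{BD}. It is the ring of functions $a$ on irreducible representations of $G(F_v)$ which depend only on the cuspidal support, and such that $\lambda\mapsto a(M,\omega_\lambda)$ is regular on $\Lambda_M$ for every supercuspidal pair $(M,\omega)$. It acts on $\calH_v$, commuting with left and right translations, and $\pi(ah)=a(\pi)\pi(h)$. It acts by scalars on any representation induced from an irreducible one. Only finitely many components have vectors fixed by a given compact open subgroup. Finally, $h\in\calH_v$ is determined by the operators $\pi(h)$ with $\pi$ irreducible.

We say that $a$ has degree $d$ if $a(\pi_z)=z^da(\pi)$. It then shifts degrees in $\calH_v$ by $d$. Putting $a^\vee(\pi)=a(\pi^\vee)$, we have $(ah)^\vee=a^\vee h^\vee$.

\subsection{Local constants and $L$-functions}

For an $\ell$-adic representation $V$ of $W_v$ or $W_F$, let $V_z$ be its twist by the unramified character $\Fr_v\mapsto z^{d_v}$. We write $V_z^\vee$ for the dual of $V_z$. For a representation $V$ of $W_v$ put
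$$
L_v(V)=\det(1-q_v^{-1/2}\Fr_v\mid V^{I_v})^{-1},\qquad \ep_v(V)=\ep(\tfrac12,V,\psi_v),\qquad
\gamma_v(V)=\ep_v(V)\frac{L_v(V^\vee)}{L_v(V)},
$$
where $\ep$ is taken with respect to the self-dual measure. We regard these as rational functions of $z$ by replacing $V$ with $V_z$.

\begin{proposition}[\cite{De}, \cite{DH}]\label{deligne}
(i) The function $\gamma_v(V_z)$ depends only on the semisimplification $V^{\rm ss}$. The factor $\ep_v$ is multiplicative in direct sums, and $\ep_v(V_z)$ is a non-zero monomial in $z$. It equals $1$ if $V$ is unramified and $\psi_v$ has conductor $\calO_v$. Moreover $\ep_v(V)\ep_v(V^\vee)=\det V(-1)$.

\noindent(ii) Let $V$ be semisimple. Let $\chi$ be a character of $F_v^\times$ of conductor $e$, and let $c\in F_v^\times$ satisfy $\chi(1+y)=\psi_v(cy)$ for $\val(y)\geq e/2$. If $e$ exceeds a bound depending only on $V|_{I_v}$, then neither $V\otimes\chi$ nor its dual has non-zero inertia invariants, and
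$$
\ep_v(V\otimes\chi)=\det V(c)^{-1}\,\ep_v(\chi)^{\dim V}.
$$
\end{proposition}

Let now $V$ be a representation of $W_F$ which is a direct sum of unramified twists of continuous Galois representations, unramified almost everywhere. Let $W^0\subset W_F$ be the geometric Galois group and let $\Fr$ be the geometric Frobenius of $W_F/W^0$. Using invariants and coinvariants, put
$$
A_V(z)=\det(1-q^{-1/2}z\,\Fr\mid V^{W^0}),\qquad B_V(z)=\det(1-q^{1/2}z\,\Fr\mid V_{W^0}).
$$
These are the contributions of $H^0$ and $H^2$ to Grothendieck's formula for $L(V_z)=\prod_vL_v(V_z)$.

\begin{theorem}[Grothendieck, Deligne \cite{De}, Laumon \cite{Lau}]\label{FE}
The power series $A_V(z)B_V(z)L(V_z)$ is a polynomial, and
$$
L(V_z)=L(V_z^\vee)\prod_v\ep_v(V_z)
$$
as rational functions of $z$.
\end{theorem}

\begin{lemma}\label{divides}
For every place $v$, the polynomial $A_V$ divides $L_v(V_z)^{-1}$ and $B_V$ divides $L_v(V_z^\vee)^{-1}$ in $\C[z^{\pm1}]$. The same holds with $V$ replaced by $(V|_{W_v})^{\rm ss}$ in the local factors.
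\end{lemma}

\begin{proof}
The space $V^{W^0}$ is a subspace of $V^{I_v}$ on which $\Fr_v$ acts as $\Fr^{d_v}$, and $1-x$ divides $1-x^{d_v}$. This proves the assertion on $A_V$. Up to a unit, $L_v(V_z^\vee)^{-1}$ equals $\det(1-q_v^{1/2}z^{d_v}\Fr_v\mid V_{I_v})$, and $V_{W^0}$ is a quotient of $V_{I_v}$. This proves the assertion on $B_V$. Finally $L_v(U_z)^{-1}$ divides $L_v(U^{\rm ss}_z)^{-1}$ for any representation $U$ of $W_v$.
\end{proof}

\subsection{Langlands parameters}\label{param}

The next theorem is \cite[Th\'eor\`eme 0.1]{GL}, which rests on \cite{VL}, together with \cite{Li} for contragredients.

\begin{theorem}\label{GL}
For every split reductive group $M$ and every place $v$, there is a map $\pi\mapsto\varphi_\pi$ from irreducible smooth representations of $M(F_v)$ to conjugacy classes of semisimple parameters $W_v\to M^\flat$, with the following properties.

\noindent(i) For $\GL_r$ it is the semisimplification of the correspondence of \cite{LRS}.

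\noindent(ii) It is compatible with parabolic induction, twists by characters, central characters and products. Contragredients correspond under the Chevalley involution.

\noindent(iii) Let $\tau$ be a cuspidal automorphic representation of $M(\A)$. There is a parameter $\varphi_\tau:W_F\to M^\flat$, unramified wherever $\tau$ is, whose restriction to $W_v$ has semisimplification $\varphi_{\tau_v}$ for every $v$. It is the twist of a continuous Galois parameter by an element of $\Lambda_M$.
\end{theorem}

In the references $\tau$ is assumed trivial on a cocompact lattice of the centre. One reduces to this case by twisting with an element of $\Lambda_M$.

If $\pi$ is an irreducible representation of $G(F_v)$ with central character $\omega_\pi$, we thus have
\begin{equation}\label{compat}
V_{\pi^\vee}=V_\pi^\vee,\qquad V_{\pi\otimes(\chi\circ\sigma)}=V_\pi\otimes\chi,\qquad\det V_\pi=\omega_\pi\circ\delta.
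\end{equation}
A \emph{cuspidal pair} consists of a standard Levi subgroup $M$ of $G$ and a cuspidal automorphic representation $\tau$ of $M(\A)$, not necessarily unitary. We attach to it the induced representation $\Pi=\bigotimes\Pi_v$ of $G(\A)$ and the representation $V=\rho\circ\varphi_\tau$ of $W_F$.

Locally or globally, if a parameter takes values in $M^\flat$, then its composition $V$ with $\rho$ decomposes as $\bigoplus_\mu V_\mu$ under the torus $\Lambda_M$. Each weight satisfies $\mu(\sigma^\flat(z))=z$. Twisting the parameter by $\lambda\in\Lambda_M$ replaces $V$ by
\begin{equation}\label{weights}
V_\lambda=\bigoplus_\mu(V_\mu)_{\mu(\lambda)}.
\end{equation}

\subsection{Spectral decomposition}

We use Langlands' spectral decomposition over function fields \cite{Mo}, \cite[Chapters IV and VI]{MW}, in the following form. Denote by $\Lambda_M^1$ the maximal compact subgroup of $\Lambda_M$.

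\begin{theorem}\label{SD}
There is a countable set of data $\frakd$, each consisting of a standard Levi subgroup $M$, a cuspidal pair $(M',\tau)$ with $M'\subset M$, and linear forms $\kappa_{\frakd,\lambda}$ on $\calH_\A$ for $\lambda\in\Lambda_M^1$, with the following properties.

\noindent(i) The form $\kappa_{\frakd,\lambda}$ is invariant under left and right translation by $G(F)$.

\noindent(ii) If $\Pi_\lambda(h)=0$, where $\Pi_\lambda$ is induced from $\tau_\lambda$, then $\kappa_{\frakd,\lambda}(h)=0$.

\noindent(iii) The map $\lambda\mapsto\kappa_{\frakd,\lambda}(h)$ is the restriction of a rational function $\kappa_\frakd(h)\in\C(\Lambda_M)$ which is regular along $\Lambda_M^1$.

\noindent(iv) Only finitely many $\kappa_\frakd$ are non-zero on the functions bi-invariant under a given compact open subgroup, and
$$
\sum_{\xi\in G(F)}h(\xi)=\sum_\frakd\int_{\Lambda_M^1}\kappa_{\frakd,\lambda}(h)\,d\lambda.
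$$
\end{theorem}

Here $\frakd$ runs over the discrete automorphic representations of Levi subgroups $M$ up to unitary twist, and $\tau$ is a cuspidal support of $\frakd$. Up to a constant, $\kappa_{\frakd,\lambda}(h)$ is the value at $(1,1)$ of the usual kernel $\sum_\phi E(x,h\phi,\lambda)\overline{E(y,\phi,\lambda)}$ formed with Eisenstein series.

\section{Exotic Fourier operator}

In this section we fix a place $v$ and drop it from the notation $\calH_v$, $\calZ_v$.

\subsection{Gamma functions and the Bernstein centre}

For an irreducible representation $\pi$ of $G(F_v)$ put
$$
P(\pi)=L_v(V_\pi)^{-1},\qquad \ep(\pi)=\ep_v(V_\pi).
$$
By (\ref{compat}) we have $P^\vee(\pi)=L_v(V_\pi^\vee)^{-1}$. The gamma function is therefore $\ep P/P^\vee$.

\begin{lemma}\label{centre}
The functions $P$ and $\ep$ belong to $\calZ$, and $\ep$ is invertible. The element $P-1$ is a sum of elements of degrees $d_v,2d_v,\dots,Nd_v$.
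\end{lemma}

\begin{proof}
Both functions depend only on the cuspidal support by Theorem \ref{GL}(ii). Let $(M,\omega)$ be a supercuspidal pair and apply (\ref{weights}) to $\varphi_\omega$. We get
\begin{equation}\label{Pformula}
P(M,\omega_\lambda)=\prod_\mu\prod_\alpha\left(1-q_v^{-1/2}\alpha\,\mu(\lambda)^{d_v}\right),
\end{equation}
where $\alpha$ runs over the eigenvalues of $\Fr_v$ on $V_\mu^{I_v}$. By Proposition \ref{deligne}(i), $\ep(M,\omega_\lambda)$ is a non-zero constant times a character of $\Lambda_M$. The assertion on degrees follows from $\mu(\sigma^\flat(z))=z$.
\end{proof}

\subsection{Spectral definition}\label{spectral}

Let $\calH^+$ be the space of functions $f$ on $G(F_v)$ which are bi-invariant under some compact open subgroup, with $f_d\in\calH$ for all $d$ and $f_d=0$ for $d\ll0$. Define $\calH^-$ in the same way, with $f_d=0$ for $d\gg0$. On the functions of a given level, an element of $\calZ$ acts as a finite sum of homogeneous elements. Hence $\calZ$ acts on $\calH^\pm$. By Lemma \ref{centre} and the geometric series, $P$ is invertible on $\calH^+$ and $P^\vee$ is invertible on $\calH^-$.

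For $f=P^{-1}h\in\calH^+$ with $h\in\calH$, put
$$
\hat f=(P^\vee)^{-1}\ep h\in\calH^-,\qquad \bfF(f)=(\hat f)^\vee=P^{-1}\ep^\vee h^\vee.
$$
Let $\pi$ be irreducible or induced from an irreducible representation, and let $V$ be the corresponding semisimple representation of $W_v$. The series $\sum_d\pi(f_d)z^d$ is the expansion at $0$ of a rational function $\pi_z(f)$. The series $\sum_d\pi(\hat f_d)z^d$ is the expansion at $\infty$ of a rational function $\pi_z(\hat f)$. By construction
\begin{equation}\label{localFE}
\pi_z(\hat f)=\gamma_v(V_z)\,\pi_z(f).
\end{equation}

The \emph{basic function} is $b_v=P^{-1}1_v$. Its component of degree $jd_v$ has Satake transform $q_v^{-j/2}\Tr\Sym^j\rho$. In particular its component of degree $0$ is $1_v$.

\begin{proposition}\label{Fprop}
(i) The operator $\bfF$ preserves $P^{-1}\calH$, and it sends $g\mapsto f(x^{-1}gy)$ to $g\mapsto\bfF(f)(y^{-1}gx)$.

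\noindent(ii) The operator $\bfF^2$ is the translation by $\delta(-1)$.

\noindent(iii) If $\psi_v$ has conductor $\calO_v$, then $\bfF(b_v)=b_v$.
\end{proposition}

\begin{proof}
Assertion (i) holds because $\calZ$ commutes with translations. We have $\bfF^2f=\ep^\vee\ep f$, and $\ep^\vee\ep(\pi)=\omega_\pi(\delta(-1))$ by Proposition \ref{deligne}(i) and (\ref{compat}). This gives (ii). In (iii) we have $\ep^\vee1_v=1_v$, because spherical representations have unramified parameters.
\end{proof}

The \emph{Fourier kernel} is the distribution
$$
\Phi_\rho(h)=\bfF(h)(1)=\hat h(1),\qquad h\in\calH.
$$
It is invariant under conjugation, and $\bfF(h)(x)$ is its value on $y\mapsto h(x^{-1}y)$. By (\ref{localFE}) it determines the gamma function. Up to normalization it is the distribution considered in \cite{BK}.

\subsection{Schwartz spaces}\label{schwartz}

By a \emph{Schwartz space} we mean a subspace $\calS_v$ of $P^{-1}\calH$ which contains $\calH$ and $b_v$, is stable under translations and under $\bfF$, and satisfies the following condition.

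\medskip

\noindent(L) For every cuspidal pair and every $f\in\calS_v$, the function $L_v(V_z)^{-1}\,\Pi_{v,z}(f)$ is a Laurent polynomial in $z$.

\medskip

\noindent In (L) the local factor is that of the global representation $V$, without semisimplification.

\begin{proposition}\label{minimal}
For any $G$ and $\rho$, the space $\calH+\bfF(\calH)+P^{-1}(\calH*1_v*\calH)$ is a Schwartz space.
\end{proposition}

\begin{proof}
The ideal $\calH*1_v*\calH$ is stable under $\calZ$ and under $h\mapsto h^\vee$, and $\bfF^2(\calH)=\calH$. So only (L) needs proof. It is clear for $f\in\calH$. If $f\in\bfF(\calH)$ then $\hat f\in\calH$. By (\ref{localFE}) and Proposition \ref{deligne}(i) we have
\begin{equation}\label{Q}
L_v(V_z)^{-1}\,\Pi_{v,z}(f)=\ep_v(V_z)^{-1}L_v(V_z^\vee)^{-1}\,\Pi_{v,z}(\hat f),
\end{equation}
and the right hand side is a Laurent polynomial. Finally let $f=P^{-1}h$ with $h\in\calH*1_v*\calH$, and suppose $\Pi_{v,z}(h)\neq0$. Then $\Pi_v$ has a non-zero $G(\calO_v)$-fixed vector, so $\tau_v$ is unramified, and so is $V$ at $v$. Hence the left hand side of (\ref{Q}) equals $\Pi_{v,z}(h)$.
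\end{proof}

\begin{example}
Let $G=\GL_r$. For a generic irreducible $\pi$ let $U_\pi$ be the composition of $\rho$ with its Weil--Deligne parameter. Let $\calS_v$ be the space of $f\in P^{-1}\calH$ such that $L_v(U_{\pi,z})^{-1}\pi_z(f)$ is a Laurent polynomial for all generic $\pi$. It contains $\calH$, and it contains $b_v$ since generic spherical representations have trivial monodromy. It is stable under $\bfF$ by (\ref{localFE}) applied to $\pi^\vee$.

To check (L), let $(M,\tau)$ be a cuspidal pair. For $\lambda$ in a Zariski dense subset of $\Lambda_M$, the representation $\Pi_{\lambda,v}$ is irreducible and generic. By \cite[Corollaire VII.5]{Laf1} its $L$-factor is then $L_v(V_\lambda)$. So (L) holds for these $\tau_\lambda$. It asserts that $\Pi_{\lambda,v,z}(Pf)$ is divisible by a polynomial in $z$ with constant term $1$, and both depend regularly on $\lambda$. It therefore holds for all $\lambda$.
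\end{example}

\section{Poisson summation}

Choose a Schwartz space $\calS_v$ at each place, and let $\calS(\A)$ be their restricted tensor product with respect to the $b_v$. By Proposition \ref{Fprop}(iii) the maps $f\mapsto\hat f$ and $\bfF$ are defined on $\calS(\A)$.

The function $b_v-1_v$ lives in degrees $\geq d_v$, and only finitely many places have a given degree. Hence for $f\in\calS(\A)$ all the components $f_d$ and $\hat f_d$ lie in $\calH_\A$. They vanish for $d\ll0$ and for $d\gg0$ respectively. Since $G(F)$ lies in degree $0$, the sums
$$
\Theta(f)=\Theta(f_0),\qquad\Theta(\bfF f)=\Theta(\hat f_0)
$$
are finite.

\subsection{Poles of zeta operators}

Fix a cuspidal pair, with associated $\Pi$ and $V$, and put $A=A_V$ and $B=B_V$. For $f\in\calS(\A)$ the operators below act on the finite-dimensional space of vectors of $\Pi$ fixed by a suitable compact open subgroup.

\begin{proposition}\label{poles}
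The series $\sum_d\Pi(f_d)z^d$ and $\sum_d\Pi(\hat f_d)z^d$ are the expansions at $0$ and at $\infty$ of the same rational function $Z_\Pi(f)$. Suppose that $f=\bigotimes f_v$, that $f_v\in\calH_v$ at $i\geq 0$ places, and that $\bfF(f_v)\in\calH_v$ at $j\geq0$ other places. Then
$$
A^{1-i}B^{1-j}Z_\Pi(f)
$$
is a Laurent polynomial.
\end{proposition}

\begin{proof}
We may assume that $f$ is a pure tensor. Put $Q_v=L_v(V_z)^{-1}\Pi_{v,z}(f_v)$. This is a Laurent polynomial by (L), and for almost all $v$ it is the projector onto the spherical line. Formula (\ref{Q}) holds for every $f_v\in\calS_v$, so that
$$
\sum_d\Pi(f_d)z^d=L(V_z)\bigotimes_vQ_v,\qquad
\sum_d\Pi(\hat f_d)z^d=L(V_z^\vee)\prod_v\ep_v(V_z)\bigotimes_vQ_v.
$$
The first assertion now follows from Theorem \ref{FE}.

If $f_v\in\calH_v$, then $Q_v$ is divisible by $L_v(V_z)^{-1}$, hence by $A$ (Lemma \ref{divides}). If $\bfF(f_v)\in\calH_v$, then by (\ref{Q}) it is divisible by $L_v(V_z^\vee)^{-1}$, hence by $B$. So $\bigotimes Q_v$ is divisible by $A^iB^j$. We conclude because $AB\,L(V_z)$ is a polynomial.
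\end{proof}

\begin{lemma}\label{nopoles}
If $Z_\Pi(f)$ is a Laurent polynomial for every cuspidal pair, then $\Theta(f)=\Theta(\bfF f)$.
\end{lemma}

\begin{proof}
The two expansions of $Z_\Pi(f)$ coincide, so $\Pi(f_0-\hat f_0)=0$ for every cuspidal pair. By Theorem \ref{SD}(ii) and (iv) we get $\Theta(f_0-\hat f_0)=0$.
\end{proof}

The case $i=j=1$ of Proposition \ref{poles} now gives the following.

\begin{theorem}\label{poisson}
Let $f=\bigotimes f_v\in\calS(\A)$. If $f_v\in\calH_v$ and $\bfF(f_w)\in\calH_w$ for two distinct places $v$ and $w$, then $\Theta(f)=\Theta(\bfF f)$.
\end{theorem}

\subsection{Boundary terms}

Fix a datum $\frakd$ as in Theorem \ref{SD} and put $\Lambda=\Lambda_M$. By (\ref{weights}), the polynomials $A$ and $B$ attached to $\tau_\lambda$ have the form
$$
A=\prod_\beta(1-\beta(\lambda)z)^{m_A(\beta)},\qquad B=\prod_\beta(1-\beta(\lambda)z)^{m_B(\beta)}.
$$
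Here $\beta$ runs over a finite set of distinct functions on $\Lambda$, each a non-zero constant times a character, and the exponents are non-negative integers independent of $\lambda$. We regard $A$ and $B$ as polynomials over the field $\C(\Lambda)$.

\begin{lemma}\label{family}
For $f\in\calS(\A)$, the series $\sum_d\kappa_\frakd(f_d)z^d$ and $\sum_d\kappa_\frakd(\hat f_d)z^d$ are the expansions at $0$ and at $\infty$ of the same function $Z_\frakd(f)\in\C(\Lambda)(z)$. If $f$ is as in Proposition \ref{poles}, then $A^{1-i}B^{1-j}Z_\frakd(f)\in\C(\Lambda)[z^{\pm1}]$.
\end{lemma}

\begin{proof}
We may assume that $f$ is as in Proposition \ref{poles}. Multiply the first series by the expansion of $A^{1-i}B^{1-j}$ at $0$, and the second by its expansion at $\infty$. These expansions have coefficients regular on $\Lambda$, and each coefficient of either product is a finite sum.

Fix $\lambda\in\Lambda^1$. By Proposition \ref{poles} the two products coincide when $\kappa_\frakd$ is replaced by $\Pi_\lambda$. By Theorem \ref{SD}(ii) they then coincide when $\kappa_\frakd$ is replaced by $\kappa_{\frakd,\lambda}$. As $\Lambda^1$ is Zariski dense in $\Lambda$, the two products are equal. The first is bounded below in degree and the second is bounded above, so both are the same Laurent polynomial.
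\end{proof}

We keep only the poles at which $A$ has larger multiplicity than $B$, and put
$$
R_\frakd(f)=\sum_{m_A(\beta)>m_B(\beta)}\Res_{z=1/\beta}\left(Z_\frakd(f)\,\frac{dz}{z}\right)\in\C(\Lambda).
$$
This function may have poles on $\Lambda^1$, along the hypersurfaces $\beta=\beta'$. We therefore choose once and for all a linear form $\int^*$ on $\C(\Lambda)$ which agrees with $\int_{\Lambda^1}d\lambda$ on the functions regular along $\Lambda^1$. Put
\begin{equation}\label{theta0}
\Theta^0_\rho(f)=\Theta(f)+\sum_\frakd\int^*R_\frakd(f),\qquad
\Theta_\rho=\tfrac12\left(\Theta^0_\rho+\Theta^0_\rho\circ\bfF\right).
\end{equation}
The sum over $\frakd$ is finite by Theorem \ref{SD}(iv).

\begin{theorem}\label{boundary}
The linear form $\Theta_\rho$ is invariant under $G(F)\times G(F)$ and under $\bfF$. If $f=\bigotimes f_v$ and $f_v\in\calH_v$ at two places, then $\Theta_\rho(f)=\Theta(f)$.
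\end{theorem}

\begin{proof}
Translations by $G(F)$ preserve degrees. By Theorem \ref{SD}(i) they therefore do not change $Z_\frakd(f)$, and so $\Theta^0_\rho$ is invariant under $G(F)\times G(F)$. By Proposition \ref{Fprop}(i) the same holds for $\Theta_\rho$. Since $\bfF^2$ is the translation by $\delta(-1)\in G(F)$, we have $\Theta_\rho\circ\bfF=\Theta_\rho$.

Suppose that $f_v\in\calH_v$ at two places. By Lemma \ref{family} with $(i,j)=(2,0)$ we have
$$
Z_\frakd(f)\in(A/B)\,\C(\Lambda)[z^{\pm1}].
$$
This function has no pole at $1/\beta$ when $m_A(\beta)>m_B(\beta)$. Hence $R_\frakd(f)=0$ and $\Theta^0_\rho(f)=\Theta(f)$.

Put $f'=\bfF f$. Then $\bfF(f'_v)\in\calH_v$ at two places, and Lemma \ref{family} with $(i,j)=(0,2)$ gives
$$
Z_\frakd(f')\in(B/A)\,\C(\Lambda)[z^{\pm1}].
$$
So every pole of $Z_\frakd(f')$ other than $0$ and $\infty$ is counted in $R_\frakd(f')$. By the residue theorem, $R_\frakd(f')$ is the constant term of the expansion at $\infty$ minus that of the expansion at $0$:
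$$
R_\frakd(f')=\kappa_\frakd(\hat f'_0)-\kappa_\frakd(f'_0).
$$
This function is regular along $\Lambda^1$. By Theorem \ref{SD}(iv) we get
$$
\Theta^0_\rho(f')=\Theta(f')+\Theta(\hat f'_0)-\Theta(f'_0)=\Theta(\bfF^2f)=\Theta(f).
$$
Both terms of $\Theta_\rho(f)$ are thus equal to $\frac12\Theta(f)$.
\end{proof}

\begin{remark}
If $A$ and $B$ were coprime for every $\frakd$, the same proof would work with one place. They already have common roots for the trivial representation of $\GL_2$ and the standard $\rho$.
\end{remark}

\subsection{Compact support at one place}

Say that a Bernstein component of $G(F_v)$ is \emph{bounded} if it contains a supercuspidal pair $(M,\omega)$ such that $\varphi_\omega(W_v)$ is relatively compact in $M^\flat(\C)$. The space $\calH_v^{\rm bd}$ is the sum of the bounded components of $\calH_v$. Principal series components are bounded. For $\GL_r$ all components are bounded, by Theorem \ref{GL}(i).

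\begin{lemma}\label{bounded}
Let $f=\bigotimes f_v\in\calS(\A)$. Suppose that $f_v\in\calH_v^{\rm bd}$ and $\bfF(f_v)\in\calH_v$ at the same place $v$. Then $\Theta(f)=\Theta(\bfF f)$.
\end{lemma}

\begin{proof}
Fix a cuspidal pair. By Lemma \ref{nopoles} it is enough to prove that $Z_\Pi(f)$ is a Laurent polynomial. We may assume that $\Pi_v$ lies in a bounded component, since otherwise $Z_\Pi(f)=0$. Choose $(M,\omega)$ in this component with $\varphi_\omega$ bounded, and let $I_\lambda$ be induced from $\omega_\lambda$. Then $\Pi_v$ is a subquotient of some $I_{\lambda_0}$. In the compact picture, $I_\lambda(f_v)$ and $I_\lambda(\hat f_v)$ are matrices over the factorial ring $\C[\Lambda_M]$, and
$$
P^\vee\,I_\lambda(\hat f_v)=\ep P\,I_\lambda(f_v).
$$

We claim that $P$ and $P^\vee$ are coprime in $\C[\Lambda_M]$. In (\ref{Pformula}) we have $|\alpha|=1$. So an irreducible component of $\{P=0\}$ is a translate of $({\rm Ker}\,\mu)^\circ$ on which $|\mu|=q^{1/2}$, for some weight $\mu$. Likewise a component of $\{P^\vee=0\}$ is a translate of some $({\rm Ker}\,\mu')^\circ$ on which $|\mu'|=q^{-1/2}$. If the two components coincide, then $\mu$ and $\mu'$ are proportional. They agree on the image of $\sigma^\flat$, so they are equal, which is a contradiction.

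Therefore $P^\vee$ divides $I_\lambda(f_v)$. Restrict to $\lambda=\lambda_0\sigma^\flat(z)$ and pass to the subquotient $\Pi_v$. We find that $\Pi_{v,z}(f_v)$ is divisible by $P^\vee(\Pi_{v,z})$, hence by $B$ (Lemma \ref{divides}). In the notation of the proof of Proposition \ref{poles}, $Q_v$ is then divisible by $AB$, and so $Z_\Pi(f)$ is a Laurent polynomial.
\end{proof}

\begin{theorem}\label{oneplace}
There is an $\bfF$-invariant linear form $\Theta'_\rho$ on $\calS(\A)$ such that $\Theta'_\rho(f)=\Theta(f)$ whenever $f=\bigotimes f_v$ and $f_v\in\calH_v^{\rm bd}$ for some $v$.
\end{theorem}

\begin{proof}
Let $E$ be the span of these functions $f$ and put $E'=\bfF^{-1}(E)$. We first show that $\Theta=\Theta\circ\bfF$ on $E\cap E'$.

Let $f\in E\cap E'$. Choose a finite set $\Sigma$ of places so large that the pure tensors expressing $f$ in $E$ and in $E'$ have their distinguished place in $\Sigma$ and have factor $b_v$ outside $\Sigma$. For $v\in\Sigma$, choose a basis of $\calS_v$ which contains a basis of $\calH_v^{\rm bd}$ and a basis of $\bfF^{-1}(\calH_v^{\rm bd})$. In the resulting basis of $\bigotimes_{v\in\Sigma}\calS_v$, every tensor occurring in $f$ has a factor in $\calH_v^{\rm bd}$ for some $v$ and a factor in $\bfF^{-1}(\calH_w^{\rm bd})$ for some $w$. Theorem \ref{poisson} applies if $v\neq w$, and Lemma \ref{bounded} applies if $v=w$.

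There is thus a linear form $l$ on $\calS(\A)$ equal to $\Theta$ on $E$ and to $\Theta\circ\bfF$ on $E'$. The operator $\bfF^2$ preserves $E$ and $\Theta$, and $\bfF^4=1$. It follows that $l\circ\bfF^i=\Theta$ on $E$ for all $i$. We take $\Theta'_\rho=\frac14\sum_{i=0}^3l\circ\bfF^i$.
\end{proof}

\section{The Fourier kernel}

From now on $X=\mathbb{P}^1$, $F=k(t)$ and
$$
\psi_v(x)=\psi\left(\Tr_{k_v/k}\Res_v\,x\,dt/t\right),
$$
where $k_v$ is the residue field at $v$. This character has conductor $\calO_v$ for $v\neq0,\infty$. We use the Schwartz spaces of Proposition \ref{minimal}. Put $\frakp=t^{-1}\calO_\infty$, and let $J_n$ be the kernel of $G(\calO_\infty)\to G(\calO_\infty/\frakp^n)$ for $n\geq1$.

\subsection{A test function at infinity}

For $m\geq1$ prime to $2p$, define a character of $F_\infty^\times$ by
$$
\chi_m(u)=\psi\left(-\frac1m\Res_\infty\,t^m\frac{du}{u}\right).
$$
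It is trivial on $t$ and on $k^\times$. If $u=t^e\prod_i(1-a_i/t)$ with $a_i\in\overline{k}$, then $\chi_m(u)=\psi(\frac1m\sum_ia_i^m)$.

\begin{lemma}\label{chi}
Put $r=(m+1)/2$. Then $\chi_m(1+y)=\psi_\infty(t^my)$ for $y\in\frakp^r$. The character $\chi_m$ has conductor $m+1$, and $\ep_\infty(\chi_m)=1$.
\end{lemma}

\begin{proof}
For $y\in\frakp^r$ the form $dy/(1+y)-dy$ lies in $\frakp^{m+1}dt/t$, so its product with $t^m$ has no residue. Moreover $\Res_\infty\,t^mdy=-m\Res_\infty\,t^my\,dt/t$. This proves the first assertion. The conductor is $m+1$ because $\psi_\infty$ is trivial on $\frakp$ but not on $\calO_\infty$.

With $c=t^m$, Tate's formula \cite[(3.2.6)]{Ta} reads
$$
\ep_\infty(\chi_m)=\int_{c\calO_\infty^\times}\chi_m(x)^{-1}\psi_\infty(x)\,|x|^{-1/2}dx.
$$
On a coset $cu(1+\frakp^r)$ the integrand is a constant times the character $y\mapsto\psi_\infty(c(u-1)y)$ of $\frakp^r$. This character is trivial only if $u\in1+\frakp^r$. On the remaining coset we have $\chi_m(x)^{-1}\psi_\infty(x)=\chi_m(c)^{-1}\psi_\infty(c)=1$. The self-dual volume of $\calO_\infty$ is $q^{1/2}$, so the integral equals $q^{m/2}q^{1/2-r}=1$.
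\end{proof}

Consider the following two functions in $\calH_\infty$:
$$
f_{n,m}=(\chi_m\circ\sigma)^{-1}\cdot{\bf 1}_{\delta(t^m)J_n},\qquad u_{n,m}=(\chi_m\circ\sigma)^{-1}\cdot{\bf 1}_{J_n}.
$$

\begin{proposition}\label{test}
For every $n$ there is an integer $m_0(n)$ such that $\hat f_{n,m}=u_{n,m}$ for all $m\geq m_0(n)$ prime to $2p$.
\end{proposition}

\begin{proof}
The irreducible representations $\pi'$ with non-zero $J_n$-fixed vectors lie in finitely many Bernstein components. By (\ref{weights}) there are only finitely many possibilities for $V_{\pi'}|_{I_\infty}$. Choose $m_0(n)$ so that Proposition \ref{deligne}(ii) applies to all these $V_{\pi'}$ and to $\chi_m$ for $m\geq m_0(n)$.

It is enough to show that $\ep Pf_{n,m}=P^\vee u_{n,m}$, and we check this on each irreducible representation $\pi$. Write $\pi=\pi'\otimes(\chi_m\circ\sigma)$. Then
$$
\pi(f_{n,m})=\omega_{\pi'}(\delta(t^m))\,\pi'({\bf 1}_{J_n}),\qquad\pi(u_{n,m})=\pi'({\bf 1}_{J_n}).
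$$
Both operators vanish unless $\pi'$ has a non-zero $J_n$-fixed vector. In that case we apply Proposition \ref{deligne}(ii) to $V_\pi=V_{\pi'}\otimes\chi_m$, with $c=t^m$. By Lemma \ref{chi} and (\ref{compat}) we get
$$
P(\pi)=P^\vee(\pi)=1,\qquad\ep(\pi)=\det V_{\pi'}(t^m)^{-1}=\omega_{\pi'}(\delta(t^m))^{-1}.
$$
The required identity follows.
\end{proof}

\subsection{The explicit formula}

Recall that $\Gamma_{n,m}=G(F)\cap\delta(t^m)J_n$ and that $\Phi_\rho$ is the Fourier kernel at the place $0$.

\begin{theorem}\label{kernel}
For every $h\in\calH_0$ there is an integer $n_0(h)$ such that Formula (\ref{main}) holds for all $n\geq n_0(h)$ and all $m\geq m_0(n)$ prime to $2p$.
\end{theorem}

\begin{proof}
Let $\Omega$ be the set of $\xi\in G(F)$ such that
$$
\hat h(\xi)\neq0,\qquad\xi\in J_1,\qquad b(\xi^{-1})\neq0.
$$
The function $\hat h\otimes{\bf 1}_{J_1}\otimes\bigotimes_{v\in\Gm}b_v^\vee$ has compact support in degree $0$, because $\hat h\in\calH_0^-$ and $b_v^\vee-1_v$ lives in degrees $\leq-d_v$. Hence $\Omega$ is finite. Choose $n_0(h)$ such that $\Omega\cap J_n\subset\{1\}$ for $n\geq n_0(h)$. This choice does not depend on $m$.

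For $n$ and $m$ as in the statement, consider
$$
f=h\otimes f_{n,m}\otimes\bigotimes_{v\in\Gm}b_v\in\calS(\A).
$$
By Propositions \ref{test} and \ref{Fprop}(iii) we have
$$
\hat f=\hat h\otimes u_{n,m}\otimes\bigotimes_{v\in\Gm}b_v^\vee.
$$
The factor of $f$ at $0$ and the factor of $\bfF f$ at $\infty$ have compact support. So Theorem \ref{poisson} gives
$$
\sum_{\xi\in G(F)}f(\xi)=\sum_{\xi\in G(F)}\hat f(\xi).
$$
A non-zero term on the right has $\xi\in\Omega\cap J_n$. Since $u_{n,m}(1)=b_v(1)=1$, the right hand side equals $\hat h(1)=\Phi_\rho(h)$.

The left hand side is the finite sum
$$
\sum_{\xi\in\Gamma_{n,m}}h(\xi)\,b(\xi)\,\chi_m(\sigma(\xi))^{-1}.
$$
If $\xi\in\Gamma_{n,m}$ and $b(\xi)\neq0$, then $\sigma(\xi)$ is regular on $\Gm$ and has leading term $t^{mN}$. Thus $\sigma(\xi)=t^{mN}\prod_i(1-a_i/t)$, where the $a_i$ are its non-zero roots, and $\chi_m(\sigma(\xi))=\psi(p_m(\xi)/m)$.
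\end{proof}

\begin{example}
Let $\rho$ be the standard representation of $\GL_N$. Then $b_v$ is $|\det|^{N/2}$ times the characteristic function of the integral matrices. Let $h$ be the characteristic function of $x+t\,{\rm M}_N(k[[t]])$, with $x\in\GL_N(k)$. For $n=m=1$ the sum (\ref{main}) has the single term $\xi=t+x$, for which $b(\xi)=q^{-N^2/2}$ and $p_1(\xi)=-\Tr x$. We find $q^{-N^2/2}\psi(\Tr x)$. This is the value of the Godement--Jacquet kernel on $h$, and up to the constant it is the standard kernel of the finite group $\GL_N(k)$.
\end{example}

\subsection{Application to lifting}

In this subsection we do not assume that $G$ is equipped with a character $\sigma$. The pair $(G\times\GL_r,\rho\otimes{\rm std})$ always has one, namely the determinant of the second factor.

\begin{corollary}\label{lifting}
The sums (\ref{main}) for the pairs $(G\times\GL_r,\rho\otimes{\rm std})$, with $1\leq r\leq N$, determine $V_\pi$ for every irreducible representation $\pi$ of $G(K)$.
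\end{corollary}

\begin{proof}
Let $U$ be an irreducible representation of the Weil group of $K$, of dimension $r\leq N$. Let $\tau$ be the supercuspidal representation of $\GL_r(K)$ with parameter $U^\vee$. By Theorem \ref{kernel} the sums determine the kernel of $G\times\GL_r$. By (\ref{localFE}) applied to $\pi\boxtimes\tau$, they determine the rational function $\gamma_0((V_\pi\otimes U^\vee)_z)$. Its order of vanishing at $z=1$ is
$$
[V_\pi:U_{q^{1/2}}]-[V_\pi:U_{q^{-1/2}}].
$$
The multiplicities $[V_\pi:U_{q^j}]$ vanish for all but finitely many $j$. These differences, taken for all $U$, therefore determine the multiplicity of every irreducible constituent of $V_\pi$.
\end{proof}

\section{Geometric realization}

\subsection{Preliminaries}

Let $C^{(e)}$ be the scheme of effective divisors of degree $e$ on $\Gm$. We identify it with the scheme of monic polynomials $D$ of degree $e$ with $D(0)\neq0$. The $m$-th power sum of the roots is a regular function $p_m$ on $C^{(e)}$. Let ${\rm Gr}^{(e)}\to C^{(e)}$ be the Beilinson--Drinfeld Grassmannian of $G$.

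We use the following construction from \cite[\S4]{FN}; see also \cite{BNS}. The symmetrized fusion product of $e$ copies of the Satake sheaf of $\rho$ is a Weil complex $\mathcal{K}_\rho^{(e)}$ on ${\rm Gr}^{(e)}$, with support of finite type. Its restriction to the fibre over $\sum_xe_x\,x$ is the exterior product of the Satake sheaves of the representations $\Sym^{e_x}\rho$. We normalize the shifts, twists and signs so that its trace function at a $k$-point $(D,(g_v))$, with $D=\sum_ve_v\,v$, is
\begin{equation}\label{trace}
\prod_v(b_v)_{e_vd_v}(g_v).
\end{equation}

\subsection{Complexes on the loop group}

Let $LG$ be the loop group of $G$ at $0$ and let $J\subset LG$ be a principal congruence subgroup. The $k$-points of $LG/J$ are the cosets $gJ(k)$ with $g\in G(K)$. Let $Y\subset LG/J$ be a closed subscheme of finite type on which the degree is constant, equal to $d$.

Fix $n$ and $m$ such that $e=mN-d\geq0$. Consider the pairs $(D,\xi)$, where $D\in C^{(e)}$ and $\xi$ is a map $\Gm\setminus D\to G$ whose expansion at $\infty$ lies in $\delta(t^m)J_n$. The expansion of $\xi$ along $D$ defines a point of ${\rm Gr}^{(e)}$, and its expansion at $0$ defines a point of $LG/J$. Let $\calW$ be the reduced ind-scheme of pairs for which the first point lies in the support of $\mathcal{K}_\rho^{(e)}$ and the second lies in $Y$. We have morphisms
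$$
{\rm Gr}^{(e)}\xleftarrow{\ \iota\ }\calW\xrightarrow{\ \varpi\ }Y.
$$
Embed $G$ in a special linear group. On $\calW$ the poles of $\xi$ at $0$, at $\infty$ and along $D$ are bounded, so for some integer $s$ the matrix $t^sD^s\xi$ is polynomial of bounded degree. Hence $\calW$ is a scheme of finite type.

Let $\mathcal{L}_\psi$ be the Artin--Schreier sheaf with trace function $\psi$, and put
$$
{\bf\Phi}^{n,m}_{\rho,Y}=\varpi_!\left(\iota^*\mathcal{K}_\rho^{(e)}\otimes(-p_m/m)^*\mathcal{L}_\psi\right).
$$

\begin{theorem}\label{geom}
Let $n$ be large enough in terms of $J$ and $Y$, and let $m\geq m_0(n)$ be prime to $2p$ with $mN\geq d$. Then for every $gJ\in Y(k)$ we have
$$
\Tr\left(\Fr,({\bf\Phi}^{n,m}_{\rho,Y})_{gJ}\right)=\Phi_\rho({\bf 1}_{gJ(k)}).
$$
\end{theorem}

\begin{proof}
By Grothendieck's trace formula the left hand side is a sum over the points $(D,\xi)\in\calW(k)$ with $\xi\in gJ(k)$. If (\ref{trace}) is non-zero at such a point, then $D$ is the divisor of $\sigma(\xi)$ on $\Gm$. In that case (\ref{trace}) equals $b(\xi)$, and $p_m(D)=p_m(\xi)$.

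Conversely, let $\xi\in\Gamma_{n,m}\cap gJ(k)$ with $b(\xi)\neq0$. The divisor $D$ of $\sigma(\xi)$ on $\Gm$ is effective, and it has degree $mN-d=e$ by the product formula. At a point $v$ outside $D$ the element $\xi$ has degree $0$ and $b_v(\xi)\neq0$, so $\xi\in G(\calO_v)$. Thus $(D,\xi)\in\calW(k)$.

The left hand side is therefore the sum (\ref{main}) for $h={\bf 1}_{gJ(k)}$. As $Y(k)$ is finite, one integer $n$ works in Theorem \ref{kernel} for all these functions $h$.
\end{proof}

\begin{remark}
The complexes ${\bf\Phi}^{n,m}_{\rho,Y}$ commute with extension of $k$, so one pair $(n,m)$ works for any finite set of finite extensions. We have not proved that one pair works for all extensions at once, nor that these complexes are perverse, as the sheaves of \cite{LL} are.
\end{remark}

\end{document}
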